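\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newtheorem*{maincor}{Corollary~\ref{cor:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\bd}{\overline{\delta}}
\newcommand{\flip}{\leftrightarrow}
\DeclareMathOperator{\pr}{pr}
\numberwithin{equation}{section}

\begin{document}

\title{Finitely presented simple groups with prescribed Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an integer $p$ such that every finitely presented group $G$ with solvable word problem embeds without distortion in a finitely presented simple group with Dehn function equivalent to $\bd_G(n)+n^p$. Here $\bd_G$ is the superadditive closure of the Dehn function of $G$. Thus every superadditive recursive Dehn function above $n^p$ is realized by a simple group, and a finitely generated group has word problem in $\mathsf{NP}$ if and only if it embeds in a finitely presented simple group with polynomial Dehn function.
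\end{abstract}

\maketitle

\section*{Introduction}

Which functions are Dehn functions of finitely presented simple groups? Kuznetsov's solution of the word problem for these groups \cite{Kuz} shows that such a function must be recursive. The examples among infinite groups where we know the function to have been determined are all quadratic, such as the Burger--Mozes groups \cite{BM} and Thompson's group $T$ \cite{Mig}. For Thompson's group $V$ there is a sextic upper bound \cite{Lor}.

In the other direction, Zaremsky \cite{Zar} used R\"over--Nekrashevych groups to obtain an exponential lower bound. Llosa Isenrich, Schesler and Wu \cite{LSW} showed that the Dehn function of any finitely presented linear group over $\mathbb{Q}$ occurs as a lower bound. More recently, OpenAI \cite{OAI} proved the Boone--Higman conjecture: every finitely generated group with solvable word problem embeds in a finitely presented simple group. As anticipated in \cite{Zar}, this gives arbitrarily large recursive lower bounds. None of these three results identifies the Dehn function of the simple group. Moreover, the simple groups in \cite{OAI} are twisted Brin--Thompson groups containing $2V$, so by \cite{Bir} they do not have polynomial Dehn function unless $\mathsf{NP}=\mathsf{coNP}$.

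\medskip

Here we give a different construction, for which the Dehn function can be computed and, above a fixed polynomial, chosen in advance. Write $\bd_G$ for the least superadditive function bounding the Dehn function $\delta_G$ from above.

\begin{mainthm}
There is an integer $p$ such that every finitely presented group $G$ with solvable word problem is an undistorted subgroup of a finitely presented simple group $S$ with
\[
\delta_S(n)\simeq \bd_G(n)+n^p.
\]
\end{mainthm}

\begin{maincor}
\textup{(a)} A superadditive function $f\succeq n^p$ is equivalent to the Dehn function of a finitely presented simple group if and only if it is equivalent to the Dehn function of a finitely presented group with solvable word problem.

\textup{(b)} A finitely generated group has word problem in $\mathsf{NP}$ if and only if it embeds in a finitely presented simple group with polynomially bounded Dehn function. The embedding can be chosen undistorted.
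\end{maincor}

For instance, $G=BS(1,2)$ yields a simple group whose Dehn function is exactly exponential, and the groups of \cite{SBR} yield $n^\alpha$ for every real algebraic number $\alpha\ge p$. Part~(b) is the theorem of Birget, Olshanskii, Rips and Sapir \cite{BORS} with a simple target.

We do not treat the range between $n^2$ and $n^p$. The exponent $p$ comes from a single application of \cite{BORS}, and we have not estimated it. Superadditivity is conjecturally no restriction, since every Dehn function is expected to be equivalent to a superadditive one \cite{GS}.

Our group $S$ has index two in a group generated by a graph product $W\ge G$ and an involution $c$. The involution normalizes a subgroup $L\le W$, and there are finitely many further relations, which should be pictured as squares. We build $L$ in stages, so that every geodesic in the resulting square complex acquires a strip of squares running along it. These strips force simplicity. Although $L$ is not finitely generated, the relations it imposes follow from those of one fixed subgroup $U\le W$ with polynomial Dehn function. The stages are so far apart that their other effects on area are negligible.

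Several ingredients are borrowed. Combining the recursion theorem with very long codes is an idea from \cite{OAI}, though we use no result of that paper. The group $U$ is built with the doubling and rope tricks of Higman \cite{Hig}. Simple groups were obtained from infinitely generated edge groups by Camm \cite{Cam}, and from square complexes in \cite{BM}. Our normal form theorem is an algebraic version of Gromov's link condition for cube complexes \cite{Gro}.

\medskip

Section~\ref{sec:dehn} contains background and the construction of $U$. Section~\ref{sec:edge} introduces $W$ and $L$. The simple groups are built in Section~\ref{sec:examples}, and their Dehn functions are computed in Section~\ref{sec:area}.

%-------------------------------------------------
\section{Dehn functions and a universal group}\label{sec:dehn}

We first fix notation and state the results that we quote, and then build a group that does not depend on $G$.

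\subsection{Dehn functions}

Given a finite presentation of $G$, the number $\delta_G(n)$ is the largest area of a word of length at most $n$ that represents the identity. We write $f\preceq g$ if $f(n)\le Kg(Kn)+Kn$ for some $K$, and $f\simeq g$ if $f\preceq g\preceq f$. Up to $\simeq$, the function $\delta_G$ is unchanged by a change of presentation or by passing to a finite index subgroup. Its \emph{superadditive closure} is
\[
\bd_G(n)=\max\{\delta_G(n_1)+\dots+\delta_G(n_j)\mid n_1+\dots+n_j\le n\}.
\]
Both functions are computable when $G$ has solvable word problem.

\begin{cit}\cite{BORS}\label{cit:bors}
A finitely generated group has word problem in $\mathsf{NP}$ if and only if it embeds in a finitely presented group with polynomially bounded Dehn function. The embedding can be chosen undistorted.
\end{cit}

\begin{cit}\cite{Bri,GS}\label{cit:free}
For non-trivial finitely presented groups $G$ and $Q$ we have $\delta_{G*Q}\simeq\bd_G+\bd_Q$.
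\end{cit}

\begin{cit}\cite{LT}\label{cit:sep}
A planar graph with $N$ vertices has a set of $O(\sqrt N)$ vertices whose removal leaves components with at most $2N/3$ vertices each.
\end{cit}

\subsection{The universal group}

Let $F$ be free of rank three, with word length $\|\cdot\|$. A \emph{program} is a multitape Turing machine that prints a list of elements of $F$. Number the programs $1,2,\dots$ in a standard way. Let $H_i(t)$ be the subgroup generated by the elements that program $i$ has printed by time $t$.

\begin{definition}[Punctual]
Program $i$ is \emph{punctual up to time $t$} if, for all $t'\le t$, every element of $H_i(t')\setminus H_i(t'-1)$ has length at least $\sqrt[3]{t'}$. Let $H_i$ be the union of the $H_i(t)$ over all such $t$.
\end{definition}

Using Stallings graphs, one can test punctuality up to time $t$ in time polynomial in $i+t$. To decide whether $x\in H_i$, it suffices to consider times $t\le\|x\|^3$. So this can be decided in time polynomial in $i+\|x\|$.

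\begin{proposition}\label{prop:U}
There exist a finitely presented group $U$ with polynomially bounded Dehn function, a finite generating set $\Sigma_U$, a positive integer $C_0$, and embeddings $\phi_i,\phi_i'\colon F\to U$ computable from $i$, such that $\phi_i(x)=\phi_i'(y)$ if and only if $x=y\in H_i$.

Moreover, for each finite set $I$ of indices there is a symmetric subadditive length function $|\cdot|$ on $U$, bi-Lipschitz to word length and equal to $1$ on $\Sigma_U$, such that for $i\in I$ and $x,y\in F$:
\begin{itemize}
\item[(a)] $|\phi_i(x)|=|\phi'_i(x)|=\|x\|/C_0$;
\item[(b)] $|\phi_i(xv)|+|\phi_i'(v^{-1}y)|=|\phi_i(x)\phi'_i(y)|$ for some $v\in H_i$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $F_+=F*\langle h\rangle$, and let $H\le F_+$ be the free product of the subgroups $h^iH_ih^{-i}$. Membership in $H$ is decidable in polynomial time. Hence so is the word problem of the double $D=F_+*_HF_+'$, since moving a syllable to the other factor preserves its length. By Citation~\ref{cit:bors}, $D$ lies in a finitely presented group $U_0$ with polynomially bounded Dehn function, and the word lengths satisfy $\|x\|_D\le C_0\|x\|_{U_0}$ for some $C_0$. Set
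\[
U=\langle U_0\times D,\ z\mid z(x,1)z^{-1}=(x,x)\text{ for }x\in D\rangle.
\]
Let $\Sigma_U$ consist of $z$ and the non-trivial generators of $U_0$. Let $\phi_i(x)=(1,h^ixh^{-i})$, and define $\phi_i'$ in the same way using $F_+'$.

Let $\nu$ be word length on $D$ with respect to the usual generators together with the elements $h^ixh^{-i}$ and their copies in $F_+'$, for $i\in I$ and $x$ in the basis of $F$. Give $(u,x)\in U_0\times D$ the weight $\max(\|u\|_{U_0},\nu(x)/C_0)$, and give $z^{\pm1}$ weight $1$. Let $|w|$ be the least total weight of a factorization of $w$. The elements $(x,1)$ and $(x,x)$ have equal weight, so removing a pinch does not increase total weight. By Britton's lemma, $|\cdot|$ agrees with the weight on $U_0\times D$.

For the same reason, a relation of length $n$ in $U$ follows from $O(n^2)$ conjugation relations on generators and $O(n)$ relations of length $O(n)$ in $U_0\times D$. A relation in $1\times D$ follows from its copy in $U_0\times1$, the $z$-conjugate of that copy, and commutators. So $U$ is finitely presented with polynomially bounded Dehn function.

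The map $D\to F$ that identifies the two factors and kills $h$ proves (a). For (b), remove pinches from a $\nu$-geodesic word for the element of $D$ in question. By the normal form theorem for amalgams, the result is $h^ixh^{-i}w$ followed by the copy of $w^{-1}h^iyh^{-i}$, for some $w\in H$. The normal closure of $F$ in $F_+$ retracts onto its free factor $h^iFh^{-i}$. This retraction does not increase length, and it takes $H$ to $h^iH_ih^{-i}$. Applying it to both syllables gives $v$.
\end{proof}

%-------------------------------------------------
\section{Vertex groups and edge groups}\label{sec:edge}

From now on $G$ is a finitely presented group with solvable word problem.

\subsection{The vertex group}

Let $W$ be the graph product of $G$, $U$, and infinite cyclic groups with generators $o_1$, $o_2$, and $a_y,b_y$ for $y\in\{d,e,f,g,t_1,t_2\}$. The commutation relations are that $o_1$ commutes with $o_2$, $G$, $U$ and every $a_y$, and that $o_2$ commutes with every $b_y$. We also write $y$ for the element $a_yb_y$. Let $\Sigma$ consist of the cyclic generators, $\Sigma_U$, and finitely many non-trivial generators of $G$. Each element of $\Sigma$ commutes with $o_1$ or with $o_2$.

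A \emph{normal word} is a reduced word in the sense of graph products \cite{Gre}. It is unique up to commuting syllables. The product of two normal words is made normal by commuting syllables, cancelling syllables of one word against syllables of the other, and merging at most one further pair from each factor group. Let $|w|$ be the sum of the lengths of the syllables of $w$. Here $U$ carries the length from Proposition~\ref{prop:U}, for a set $I$ specified below, and the other factors carry word length.

The group $W$ is a multiple HNN extension of $\langle G,U,o_1,o_2\rangle$ with stable letters $a_y,b_y$. Let $\star$ be the base vertex of its Bass--Serre tree, and call the edges belonging to $a_y$ or $b_y$ the \emph{$y$-edges}. The \emph{trace} of $w$ is the geodesic $[\star,w\star]$, and $\ell(w)$ is its number of edges. The \emph{$y$-segment at position $q$} is $[q\star,qy\star]$. It is \emph{positive} or \emph{negative} according to the direction in which it is crossed. We have the following.
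\begin{itemize}
\item[(T1)] A segment determines its position.
\item[(T2)] If the trace of $w$ contains the $y$-segment at $q$, then $|w|=|q'|+|q'^{-1}w|$ for $q'\in\{q,qy\}$.
\end{itemize}
Indeed, the two edges of the segment determine $q\langle o_1\rangle$ and $qa_y\langle o_2\rangle$, which gives (T1). A normal word has no pinches, so it crosses the segment in a subword $a_yo_1^io_2^jb_y$. Commuting the two powers outward gives (T2).

\subsection{Ports and stars}

A \emph{step} is $g$ or one of the elements $gxg$ with $x\in\Sigma$. For a step $s$, the group $\Lambda_s=\langle d,e,s\rangle$ is free on these generators, and traces and lengths add along reduced words in them. Let $\iota_s\colon\Lambda_s\to F$ send $d,e,s$ to powers of the three basis elements, with exponents $C_0|d|$, $C_0|e|$, $C_0|s|$. In Section~\ref{sec:examples} we will choose indices $i(s)$ with $H_{i(s)}\le\iota_s(\Lambda_s)$. Take $I$ to be the set of these indices.

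We now list finitely many symbols $\rho$, called \emph{ports}. Each has a partner $\bar\rho$, a subgroup $\Lambda_\rho\le W$, and a length-preserving isomorphism $\theta\colon\Lambda_\rho\to\Lambda_{\bar\rho}$. In the table, $s$ runs over the steps, $u\in\Sigma_U$ and $j\in\Z/4$. The group $Z$ is defined below.
\[
\begin{array}{c|c|c|l}
\rho&\bar\rho&\Lambda_\rho&\theta\\ \hline
0&0&Z&\text{identity}\\
\pi&\pi&\langle d,e,f\rangle&d\mapsto d^{-1},\ e\mapsto e,\ f\mapsto f\\
s&s'&\langle d,e,s\rangle&\phi_{i(s)}\iota_s\\
s'&s&\phi_{i(s)}\iota_s(\Lambda_s)&(\phi_{i(s)}\iota_s)^{-1}\\
s''&s''&\phi'_{i(s)}\iota_s(\Lambda_s)&\text{identity}\\
(u,j)&(u,j)&1&\text{identity}
\end{array}
\]
Let $\Nb$ consist of $\pi$ and the ports $s$. The \emph{port graph} joins $0$ to each port in $\Nb$, joins $s'$ to $s''$, and joins $(u,j)$ to $(u,j+1)$. It is bipartite, and it remains so when each $s$ is also joined to $s'$. Color this larger graph properly with $t_1$ and $t_2$. Choose positive words $\tau_\rho$ of equal length in $t_1,t_2$, with $\tau_\rho=\tau_\sigma$ exactly when $\sigma\in\{\rho,\bar\rho\}$. Let $\omega_\rho$ be $\tau_\rho$ followed by the color of $\rho$, and set
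\[
L=\langle\,\omega_\rho\Lambda_\rho\omega_\rho^{-1}\mid\rho\text{ a port}\,\rangle.
\]
By $t$-edges and $t$-segments we mean those belonging to $t_1$ or $t_2$.

\begin{definition}[Route]
A \emph{route} from $\rho_0$ to $\rho_r$ is a product
\[
\lambda_0\,(\omega_{\rho_0}^{-1}\omega_{\rho_1})\,\lambda_1\cdots(\omega_{\rho_{r-1}}^{-1}\omega_{\rho_r})\,\lambda_r
\]
in which consecutive ports differ, the \emph{terms} $\lambda_j$ lie in $\Lambda_{\rho_j}$, and $\lambda_j\ne1$ for $0<j<r$. The routes from $\rho$ to $\sigma$ represent exactly the elements of $\omega_\rho^{-1}L\omega_\sigma$.
\end{definition}

The group $Z$ is a union of groups $1=Z_0\le Z_1\le\cdots$. We write $L_k$ for $L$ with $Z_k$ in place of $Z$. At \emph{stage} $k\ge1$ we choose an integer $m_k$ and finitely many stars, possibly none.

\begin{definition}[Star, traversal]
A \emph{star} of stage $k$ is a finite set $P\subseteq W$, with a non-zero integer $n(v)$ for each $v\in P$, such that for all $v,v'\in P$:
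\begin{itemize}
\item[(S)] every route of $L_{k-1}$ between ports in $\Nb$ that represents $v^{-1}v'$ has only one term, and $v^{-1}v'\notin\Lambda_\pi\setminus\{1\}$.
\end{itemize}
The integers $n(v)$ must all be distinct, over all stars of all stages. The \emph{legs} of the star are the elements $\lambda_v=ve^{m_k}d^{n(v)}$, and its \emph{traversals} are the elements $\lambda_v^{-1}\lambda_{v'}$ for $v\neq v'$. The traversals of stages at most $k$ generate $Z_k$.
\end{definition}

Choose an integer $\beta_k$ exceeding $\ell(v^{-1}v')+2$ for all $v,v'$ in a star of stage $k$, and exceeding $\ell(\zeta)$ for all earlier traversals $\zeta$. Put $m_0=1$. We take $m_k$ to be a multiple of $4$, so large that
\begin{equation}\label{eq:m}
m_k\ge100\beta_k,\qquad m_k\ge2^{m_{k-1}},\qquad m_k\ge\#P,\qquad 5m_k\ge|\zeta|
\end{equation}
for all stars $P$ and traversals $\zeta$ of stage $k$. Everything proved about $L$ in this section also applies to each $L_k$.

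Since $v^{-1}v'\notin\langle e\rangle$, (T1) shows that the axis of $e$ shares at most two edges with its translate by $v^{-1}v'$. So the trace of a traversal of stage $k$ consists of the following, in order: some $d$-segments; an \emph{entrance} of $m_k-\beta_k$ negative $e$-segments; a \emph{core} of at most $5\beta_k$ edges; an \emph{exit} of $m_k-\beta_k$ positive $e$-segments; and some $d$-segments.

We write elements of $Z$ as products of traversals in which no leg is followed by its own inverse. As the $n(v)$ are distinct, at least one $d$-segment survives between each exit and the next entrance. Thus the trace of a non-trivial term of a route begins and ends with edges other than $t$-edges, unless the term lies in $U\setminus\{1\}$, in which case it creates no pinch. It follows that \emph{the trace of a route is the concatenation of the translated traces of its displayed factors}, and by (T2) their lengths add.

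In particular, $L$ is the free product of the groups $\omega_\rho\Lambda_\rho\omega_\rho^{-1}$, and
\[
\theta(\omega_\rho\lambda\omega_\rho^{-1})=\omega_{\bar\rho}\theta(\lambda)\omega_{\bar\rho}^{-1}
\]
defines an automorphism of $L$ of order two. It preserves $|\cdot|$, because $|\omega_\rho^{-1}\omega_\sigma|=|\omega_{\bar\rho}^{-1}\omega_{\bar\sigma}|$. Each $l\in L$ is a product of at most $|l|$ of the evident generators of $L$ and their inverses. If $l$ involves a traversal of stage $k$, then $|l|\ge m_k$.

\subsection{Corners}

\begin{definition}[Corner, adjacent]
A \emph{corner} is a triple $(\rho,u,\sigma)$ with $\rho,\sigma$ joined in the port graph. The middle entry is $1$, except that the corners between $(u,1)$ and $(u,4)$ are $((u,1),u,(u,4))$ and $((u,4),u^{-1},(u,1))$. The associated \emph{corner element} is $\kappa=\omega_\rho u\omega_\sigma^{-1}$. Cosets $wL$ and $w'L$ are \emph{adjacent} if $w^{-1}w'\in L\kappa L$ for some corner element $\kappa$.
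\end{definition}

Let $(\rho,u,\sigma)$ be a corner, and let $A,B$ be routes starting at $\rho,\sigma$. Their \emph{overlap} is the intersection of the traces of $A$ and $uB$. If $\sigma=0$ and the first term of $B$ begins with a traversal $\zeta\in\Lambda_\rho$, we can replace $(A,B)$ by $(\zeta^{-1}A,\zeta^{-1}B)$ without changing $A^{-1}uB$. There is a symmetric move when $\rho=0$. After finitely many moves none is possible, and we then call the pair \emph{taut}.

\begin{lemma}\label{lem:overlap}
Suppose that the overlap of a taut pair contains an edge. Then one of the routes starts at the port $0$ with a traversal $\zeta$, say of stage $k$, and the overlap ends before the last $m_k/2$ segments of the exit of $\zeta$.
\end{lemma}

We call $\zeta$ the \emph{leading traversal} of the pair.

\begin{proof}
The ports $\rho,\sigma$ have different colors, so the traces cannot begin with the same $t$-edge. Hence both first terms have non-trivial trace. Up to symmetry, this forces $\rho\in\Nb$ and $\sigma=0$, with $B$ beginning with a traversal $\zeta=\lambda_v^{-1}\lambda_{v'}$.

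Let $\Pi$ be the initial part of the trace of $\zeta$ that ends with the first $m_k/4$ segments of the exit. It suffices to show that the trace of $A$ does not contain $\Pi$, so suppose that it does. All $t$-edges of $\Pi$ lie in the core. The last segment of $\Pi$ lies in the trace of some term $\lambda_j$ of $A$, with port $\rho_j$. Any earlier term with port $0$ lies between two $t$-edges of the core, so it belongs to $Z_{k-1}$.

Suppose that $\rho_j=0$. Then $\lambda_j$ is preceded by a $t$-edge, so its trace begins with at most $5\beta_k$ edges followed by $m_k/4$ positive $e$-segments. There is no room here for an entrance of stage $k$ or higher, and products of earlier traversals contain no such run of $e$-segments. This is a contradiction.

So $\rho_j\in\Nb$, and the last segment of $\Pi$ comes from a letter $e$ in $\lambda_j$. Its position lies in $\lambda_v^{-1}v'\langle e\rangle$. Since $d$ and $e$ lie in both $\Lambda_\rho$ and $\Lambda_{\rho_j}$, (T1) shows that $v^{-1}v'$ is represented by a route of $L_{k-1}$ from $\rho$ to $\rho_j$ with $j+1$ terms. By (S) we have $j=0$. Thus $\zeta\in\Lambda_\rho$, contradicting tautness.
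\end{proof}

\begin{corollary}\label{cor:bigon}
\textup{(a)} For $\rho\in\Nb$, the group $Z\cap\Lambda_\rho$ is generated by the traversals it contains. In particular $Z\cap\Lambda_\pi=1$.

\textup{(b)} No corner element lies in $L$. If $l\kappa l'=\kappa'$ with $l,l'\in L$ and $\kappa,\kappa'$ corner elements, then both come from the same corner $(\rho,u,\sigma)$, and $l=\omega_\rho\lambda\omega_\rho^{-1}$ and $l'=\omega_\sigma\lambda^{-1}\omega_\sigma^{-1}$ for some $\lambda\in\Lambda_\rho\cap\Lambda_\sigma$.
\end{corollary}

\begin{proof}
If a pair is taut and $A^{-1}uB$ fixes $\star$, then both traces equal the overlap, so they are trivial by Lemma~\ref{lem:overlap}. A route with trivial trace has one term. For (a), start with $A=B\in Z\cap\Lambda_\rho$ and make the pair taut. For the second claim in (b), start with $A^{-1}=\omega_{\rho'}^{-1}l\omega_\rho$ and $B=\omega_\sigma^{-1}l'\omega_{\sigma'}$, where $\rho',\sigma'$ are the ports of $\kappa'$. Finally, if $\kappa\in L$ then $u$ would be represented by a route between different ports, although its trace is trivial.
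\end{proof}

Let $\mu(r)$ be the largest $m_k$ with $m_k\le\max(r,1)$.

\begin{lemma}\label{lem:tight}
Every $w\in L\kappa L$ can be written as $l\kappa l'$ with
\[
|l|+|l'|\le|w|+10\mu(|w|)+C_1,
\]
where $C_1$ depends only on the length of the $\omega_\rho$. Membership in $L_k$ and adjacency of its cosets are decidable, given the first $k$ stages.
\end{lemma}

\begin{proof}
Write $\omega_0^{-1}w\omega_0=A^{-1}uB$ for a taut pair of routes ending at $0$. It suffices to arrange that $|A|+|B|\le|A^{-1}uB|+10\mu(|w|)$. If the overlap is trivial, (T2) gives this with no error term, provided that at a corner between $s'$ and $s''$ we first adjust the first terms using Proposition~\ref{prop:U}(b).

Otherwise, say $B$ begins with the leading traversal, of stage $k$. Write $B=B_1B_2$, where $B_1$ is the prefix ending with its exit. The last $m_k/2$ segments of that exit survive in the trace of $w$, so $m_k\le|w|$. By (T2),
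\[
|A^{-1}B|=|A^{-1}B_1|+|B_2|\ge|A|+|B|-2|B_1|\ge|A|+|B|-10m_k.
\]
The decision problems now reduce to finitely many instances of the word problem in $W$, which is solvable.
\end{proof}

\begin{lemma}\label{lem:triangle}
Every triple of pairwise adjacent cosets is a $W$-translate of a triple
\[
\lambda_v\omega_0^{-1}L,\qquad v\omega_\rho^{-1}L,\qquad v'\omega_\sigma^{-1}L,
\]
where $v,v'$ belong to a star of some stage $k$, the ports $\rho,\sigma$ lie in $\Nb$, and $v\omega_\rho^{-1}L_{k-1}$ and $v'\omega_\sigma^{-1}L_{k-1}$ are adjacent as cosets of $L_{k-1}$.
\end{lemma}

\begin{proof}
The triple gives a relation $A_1u_1A_2u_2A_3u_3=1$ among three routes, joined at three corners. Make all three corners taut. This process ends, since each move removes a traversal from a term with port $0$. The three traces form a tripod, so each is the union of the overlaps at its two ends. If all overlaps were trivial, each route would have one term and the port graph would contain a triangle.

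So we may choose a leading traversal $\zeta=\lambda_v^{-1}\lambda_{v'}$ of maximal stage $k$, and assume that it begins $A_1$. The last $m_k/2$ segments of its exit lie in the overlap at the other end of $A_1$. Seen from that corner they are negative. By their number, they must begin in the entrance of the leading traversal there. So after the exit of $\zeta$, the trace of $A_1$ contains no $t$-edge and no negative $e$-segment. Hence $A_1=\zeta$ is a route from $0$ to $0$.

Let $B$ be one of the other routes, read from its corner with $A_1$. It starts at a port in $\Nb$. Suppose that one of its terms with port $0$ contains a traversal of stage at least $k$. The entrance of that traversal comes after a $t$-edge, and all $t$-edges of $A_1$ lie in its core. So at most $5\beta_k$ edges of this entrance are shared with $A_1$. The remaining edges lie in the overlap at the third corner. Seen from there, they include at least $0.9m_k$ consecutive positive $e$-segments. But Lemma~\ref{lem:overlap} and the maximality of $k$ allow at most $m_k/2+5\beta_k$.

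Thus $A_2$ and $A_3$ are routes of $L_{k-1}$. The equation $\lambda_{v'}^{-1}\lambda_v=A_2u_2A_3$ now gives the result, since $d,e\in\Lambda_\rho$ for all $\rho\in\Nb$.
\end{proof}

The next lemma supplies stars that create only the triangles we want. It is the reason for including $o_1$ and $o_2$ in $W$.

\begin{lemma}\label{lem:star}
Let $w_1L_{k-1},\dots,w_rL_{k-1}$ be distinct cosets. For all large $J$, and all $R$ large in terms of $J$, there is a finite set $P$ that satisfies \textup{(S)}, contains $o_1^R$ and the elements $v_j=w_j\omega_\pi f^J$, and has the following properties.
\begin{itemize}
\item[(a)] The set $P$ is connected under right multiplication by steps and their inverses, and its differences $v^{-1}v'$ generate $W$.
\item[(b)] If $v\omega_\rho^{-1}L_{k-1}$ and $v'\omega_\sigma^{-1}L_{k-1}$ are adjacent, with $v,v'\in P$ and $\rho,\sigma\in\Nb$, then both are among the $w_jL_{k-1}$.
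\end{itemize}
\end{lemma}

\begin{proof}
Let $P_0$ be a finite connected subset of the Cayley graph of $(W,\Sigma)$ containing $1$, $\Sigma$ and the $v_j$. Put
\begin{gather*}
O_R=\{o_1^io_2^{i'}\mid i,i'\ge0,\ \max(i,i')=R\},\\
P_1=P_0O_R\cup\{v_jo_1^i\mid 1\le j\le r,\ 0\le i\le R\},\qquad P=P_1\{g^{-1},1,g\}.
\end{gather*}
Each generator commutes with $o_1$ or $o_2$, so $P_1$ is connected in the Cayley graph. Since $(vg^{-1})(gxg)=vxg$, the set $P$ is connected under steps. Its differences include $o_1^{-R}\Sigma o_1^R$. This proves (a).

Suppose that $v,v'$ violate (S) or (b), and put $w=v^{-1}v'$. Then $w$ is represented in one of three ways by routes of $L_{k-1}$: by a route with several terms, by a single non-trivial term with port $\pi$, or as $A^{-1}uB$ for a taut pair ending at ports in $\Nb$. In the last case, one of the routes starts outside $\Nb$, and its $t$-segments lie beyond the overlap by Lemma~\ref{lem:overlap}. The overlap has length bounded in terms of the earlier stages.

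Let $\chi\colon W\to\Z^2$ record the exponent sums of $o_1$ and $o_2$. Every term $\lambda$ of a route of $L_{k-1}$ has $\|\chi(\lambda)\|=O(\ell(\lambda))$. So in all three cases the trace of $w$ contains a $t$-segment or an $f$-segment, at a position $q$ with
\begin{equation}\label{eq:chi}
\|\chi(q)\|\le K\ell(w),
\end{equation}
where $K$ depends only on the earlier stages.

The vertices $v\star$ and $v'\star$ are joined to $P_0\star$ by at most two $g$-edges each. Hence $\ell(w)$ is bounded independently of $R$, and the segment at $vq$ lies in the convex hull of $P_0\star$. So $\chi(vq)$ is also bounded independently of $R$. By \eqref{eq:chi}, so are $\chi(v)$ and, symmetrically, $\chi(v')$. For large $R$ this forces $v\in v_j\langle o_1\rangle\{g^{-1},1,g\}$ and $v'\in v_{j'}\langle o_1\rangle\{g^{-1},1,g\}$ for some $j,j'$. Here $j\ne j'$, since otherwise the trace of $w$ has only $g$-edges.

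The cosets $v_j\langle f\rangle$ are distinct and independent of $J$. So $[v\star,v'\star]$ contains $J-O(1)$ consecutive $f$-segments with positions in $v_j\langle f\rangle$, and likewise for $j'$. For large $J$, each of these runs has a segment inside a term with port $\pi$, as the other terms of routes of $L_{k-1}$ have only bounded runs of $f$-segments. By (T1), the coset of $L_{k-1}$ along which that route runs is $w_jL_{k-1}$, respectively $w_{j'}L_{k-1}$. These cosets differ. So we are in the third case and the conclusion of (b) holds, a contradiction.
\end{proof}

%-------------------------------------------------
\section{The simple groups}\label{sec:examples}

Write $c_\rho=\omega_{\bar\rho}^{-1}c\,\omega_\rho$. Let $E$ be the group generated by $W$ and $c$, subject to $c^2=1$, to $cl=\theta(l)c$ for $l\in L$, and to the \emph{square relators}
\begin{equation}\label{eq:squares}
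c_\pi c_0c_\pi c_0,\qquad c_sc_0c_{s'}c_{s''},\qquad c_{(u,1)}c_{(u,2)}c_{(u,3)}c_{(u,4)}u^{-1},
\end{equation}
for all steps $s$ and all $u\in\Sigma_U$. Note that $c_\rho\lambda=\theta(\lambda)c_\rho$ for $\lambda\in\Lambda_\rho$. Let $S$ be the kernel of the map $E\to\Z/2$ that counts occurrences of $c$. To finish the definition we must choose the stars.

\subsection{Choosing the stars}

Let $\M$ be the monoid generated by the group $W$ and a symbol $c$, subject only to $cl=\theta(l)c$ for $l\in L$. We call its elements $w_0cw_1\cdots cw_n$ \emph{paths} of length $n$. An \emph{arrow} is a path $\alpha=wcw'$ of length one. Its \emph{coset} is $wL$, and we put $\alpha^{-1}=w'^{-1}cw^{-1}$. A path factors into arrows uniquely, up to moving elements of $W$ between neighbors. A \emph{backtrack} is a path $w_0cw_1cw_2$ with $w_1\in L$.

By inspection of \eqref{eq:squares}, each corner element $\kappa_1$ begins exactly one cyclic permutation $c\kappa_1c\kappa_2c\kappa_3c\kappa_4$ of a square relator or its inverse, and all the $\kappa_j$ that occur are corner elements. We call
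\begin{equation}\label{eq:flip}
w\,c\kappa_1c\,w'\ \flip\ w\,\kappa_4^{-1}c\kappa_3^{-1}c\kappa_2^{-1}\,w'\qquad(w,w'\in W)
\end{equation}
a \emph{flip}. This relation is symmetric. All these definitions also make sense over $L_k$.

\begin{definition}[Patch]
A \emph{patch} is a finite connected graph whose oriented edges $\varepsilon$ are labelled by arrows $\alpha_\varepsilon=w_\varepsilon cw_{\bar\varepsilon}^{-1}$, where $\bar\varepsilon$ is the reverse edge, such that for distinct edges $\varepsilon,\varepsilon'$ with the same origin:
\begin{itemize}
\item[(P1)] the cosets $w_\varepsilon L$ and $w_{\varepsilon'}L$ are distinct;
\item[(P2)] if they are adjacent, then there are edge paths $\varepsilon\eta$ and $\varepsilon'\eta'$ with the same endpoint such that $\alpha_\varepsilon\alpha_\eta\flip\alpha_{\varepsilon'}\alpha_{\eta'}$.
\end{itemize}
\end{definition}

A \emph{candidate} is a finite labelled graph with two distinct marked vertices $y_0,y_1$, together with finitely many proposed witnesses \eqref{eq:flip} for flips. List the candidates effectively, each one infinitely often. At stage $k$, test whether the $k$th candidate is a patch over $L_{k-1}$, with the given witnesses. This is decidable by Lemma~\ref{lem:tight}. If it is not, add no stars.

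If it is, add one star $P_y$ for each vertex $y$, by applying Lemma~\ref{lem:star} to the $w_\varepsilon$ with origin $y$. Use the same $J$ and $R$ for all $y$, with $o_1^R$ different from every $v_\varepsilon=w_\varepsilon\omega_\pi f^J$. Suitable sets can be found by search, since the required properties are decidable. Choose the integers $n_y(v)$, for $v\in P_y$, so that
\begin{equation}\label{eq:n}
n_{y'}(v_{\bar\varepsilon})=-n_y(v_\varepsilon)\ \text{ for each edge $\varepsilon$ from $y$ to $y'$},\qquad n_{y_1}(o_1^R)=n_{y_0}(o_1^R)+1.
\end{equation}

In either case, compute an integer $\gamma_k\ge\gamma_{k-1}$ bounding $|v^{-1}v'|$ within each star chosen so far, where $\gamma_0=1$. Choose $m_k$ satisfying \eqref{eq:m} and
\begin{equation}\label{eq:sparse}
\log_2m_k\ge\bigl(k\gamma_k+\bd_G(k\gamma_k)\bigr)^4.
\end{equation}

This procedure is effective once the indices $i(s)$ are given. By Kleene's recursion theorem, we may choose them so that program $i(s)$ does the following. It first computes all the indices. It then runs the procedure, and at the end of each stage it prints $\iota_s(\zeta)$ for the new traversals $\zeta\in\Lambda_s$. In particular $H_{i(s)}\le\iota_s(\Lambda_s)$, as we assumed.

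The number of new traversals does not depend on $m_k$, and their lengths are $O(m_k)$. So by taking $m_k$ large compared with the time already spent, we can ensure that stage $k$ is printed by time $m_k^3$. Every element of $Z_k\setminus Z_{k-1}$ has length at least $m_k$, so the programs are always punctual. Corollary~\ref{cor:bigon}(a) gives $H_{i(s)}=\iota_s(Z\cap\Lambda_s)$, and therefore
\begin{equation}\label{eq:match}
\theta(\Lambda_s\cap Z)=\Lambda_{s'}\cap\Lambda_{s''},
\end{equation}
where $\theta$ is the map of the port $s$.

\begin{proposition}\label{prop:fp}
The group $E$ is finitely presented.
\end{proposition}

\begin{proof}
The group $W$ is finitely presented, and $\Lambda_\rho$ is finitely generated for $\rho\ne0$. So it suffices to deduce from the other relations that $c_0$ commutes with $Z$. By Lemma~\ref{lem:star}(a), $Z$ is generated by traversals $\zeta$ that lie in some $\Lambda_s$. Conjugation by $c_s$ takes $c_0$ to $c_{s''}$. By \eqref{eq:match} it takes $\zeta$ into $\Lambda_{s''}$, which commutes with $c_{s''}$.
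\end{proof}

Consider a patch that was used at some stage. For a vertex $y$, the arrow $z_y=\lambda c_0\lambda^{-1}$ is the same for all legs $\lambda$ of $P_y$. Let $\varepsilon$ go from $y$ to $y'$, and let $\lambda,\lambda'$ be the legs at $v_\varepsilon\in P_y$ and $v_{\bar\varepsilon}\in P_{y'}$. Then \eqref{eq:n} gives $\alpha_\varepsilon=\lambda c_\pi\lambda'^{-1}$. The first square relator now gives
\begin{equation}\label{eq:strip}
z_y\alpha_\varepsilon\flip\alpha_\varepsilon z_{y'}.
\end{equation}

\subsection{Normal forms}

Write $r_j$ for the operation of flipping the $j$th and $(j+1)$st arrows of a path.

\begin{lemma}\label{lem:flips}
Flips have the following properties.
\begin{itemize}
\item[(F1)] Each $r_j$ is a well defined partial involution, and no backtrack can be flipped.
\item[(F2)] If $\alpha\beta\flip\beta'\alpha'$, then $\beta'^{-1}\alpha\flip\alpha'\beta^{-1}$ and $\beta^{-1}\alpha^{-1}\flip\alpha'^{-1}\beta'^{-1}$.
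\item[(F3)] On paths of length three, $r_1r_2r_1=r_2r_1r_2$ as partial maps.
\end{itemize}
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:bigon}(b), the left side of \eqref{eq:flip} is not a backtrack, and it determines the corner. It determines $w,w'$ up to sliding an element of $\Lambda_\rho\cap\Lambda_\sigma$ through the path. These intersections are trivial except for the second type of relator. For that type, \eqref{eq:match} says that such an element slides through all four arrows of the relator and returns unchanged. So the right side of \eqref{eq:flip} is well defined, proving (F1). Property (F2) holds because we used all cyclic permutations and inverses.

For (F3), by symmetry it suffices to consider a path on which $r_1r_2r_1$ is defined. Let $\alpha\beta\gamma$ be its image under $r_1$, and let $\beta\gamma\flip\gamma'\beta'$. The cosets of $\alpha^{-1}$, $\beta$ and $\gamma'$ are pairwise adjacent. By (F1) and (F2), they determine $\alpha\beta\gamma$ up to multiplication by $W$ at both ends. By Lemmas~\ref{lem:triangle} and~\ref{lem:star}(b), we may assume that they are, in some order, the cosets of $z_y,\alpha_\varepsilon,\alpha_{\varepsilon'}$, where $\varepsilon,\varepsilon'$ span a square of a patch as in (P2).

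Read this square from any of its vertices as a flip $\alpha_1\alpha_2\flip\alpha_3\alpha_4$. Omitting the subscripts of $z$, we obtain from \eqref{eq:strip} a closed cycle of flips
\[
\alpha_1\alpha_2z,\quad\alpha_1z\alpha_2,\quad z\alpha_1\alpha_2,\quad z\alpha_3\alpha_4,\quad\alpha_3z\alpha_4,\quad\alpha_3\alpha_4z,
\]
which alternate between $r_2$ and $r_1$. Up to exchanging $\varepsilon$ and $\varepsilon'$, the path $\alpha\beta\gamma$ is one of $z\alpha_\varepsilon\alpha_\eta$, $\alpha_{\bar\varepsilon}z\alpha_{\varepsilon'}$ or $\alpha_{\bar\varepsilon}\alpha_{\varepsilon'}z$. Each lies on such a cycle, which proves (F3).
\end{proof}

Write $\sigma\sim\sigma'$ if two paths are related by flips. Call $\sigma$ \emph{reduced} if no path equivalent to it contains a backtrack. A sequence of flips induces a permutation of the arrows. By Tits' word property \cite[Theorem~3.3.1]{BB}, any word in adjacent transpositions can be turned into any shortest word for the same permutation by braid moves and deletions of squares. So (F1) and (F3) imply that \emph{a sequence of flips can be replaced by any shortest sequence inducing the same permutation, with the same result}. In particular, equivalence classes are finite.

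\begin{proposition}\label{prop:normal}
Let $\sigma,\tau$ be reduced paths and let $\alpha,\beta$ be arrows.
\begin{itemize}
\item[(a)] Suppose that $\sigma\alpha\sim\tau\beta$. If $\alpha=\beta$, then $\sigma\sim\tau$. If $\alpha\beta^{-1}$ is not a backtrack, then $\sigma\sim\sigma'\beta'$ with $\beta'\alpha\flip\alpha'\beta$, for some path $\sigma'$ and arrows $\alpha',\beta'$.
\item[(b)] We can write $\sigma\sim\sigma'\xi$ and $\tau\sim\xi^{-1}\tau'$ with $\sigma'\tau'$ reduced.
\item[(c)] The paths $\sigma$ and $\tau$ represent the same element of $E$ if and only if $\sigma\sim\tau$. In particular, $W$ embeds in $S$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Pass from $\sigma\alpha$ to $\tau\beta$ by first moving the eventual last arrow to the end, and then permuting the others. If the first phase is empty, then $\alpha\beta^{-1}$ is a backtrack, and $\sigma\sim\tau$ when $\alpha=\beta$. Otherwise its last flip has the form $\beta'\alpha\flip\alpha'\beta$, and $\alpha\beta^{-1}$ is not a backtrack by (F1) and (F2).

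(b) We first show that if $\sigma\alpha$ is not reduced, then $\sigma\sim\sigma'\alpha^{-1}$ for some $\sigma'$. We can reach a backtrack by permuting $\sigma$ and then moving $\alpha$ to the left. Stop as soon as a backtrack appears. It is not formed by the two arrows just flipped, by (F1). It is not formed by two arrows that have both been crossed, since by (F1) and (F2) they would already have formed a backtrack before. So it is formed by the moving arrow and its left neighbor. By (F2), that neighbor can instead be moved to the right end of $\sigma$, where it becomes $\alpha^{-1}$.

Now suppose that $\sigma\tau$ is not reduced, and let $\tau_1\alpha$ be the shortest prefix of $\tau$ with $\sigma\tau_1\alpha$ not reduced. Some arrow of $\sigma\tau_1$ can be moved to the right end, becoming $\alpha^{-1}$. It comes from $\sigma$, because $\tau$ is reduced. If it reaches the end of $\sigma$ as $\beta$, then (F2) lets us move $\alpha$ to the front of $\tau$, where it becomes $\beta^{-1}$. Remove these two arrows and induct.

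(c) We define a right action of $E$ on classes of reduced paths. Let $W$ act by multiplication. Let $c$ send $\sigma$ to $\sigma'$ if $\sigma\sim\sigma'c$, and to $\sigma c$ otherwise. By (a) and (b) this is a well defined involution, and it respects $cl=\theta(l)c$.

Apply the four arrows of a square relator periodically to a class. If two consecutive arrows both increase the length, or both decrease it, then a flip shows that the orbit closes up after four arrows. Otherwise the length alternates. Then at a maximum the class has representatives ending in $\alpha$ and in $\beta^{-1}$, where $\alpha,\beta$ are consecutive in the relator. By (a), (F1) and (F2), the arrow preceding $\alpha$ also increases the length, a contradiction. So the action is well defined. The element represented by a reduced path $\sigma$ sends the class of $1$ to the class of $\sigma$, which proves (c).
\end{proof}

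Let $X$ be the graph with vertex set $E/W$ and edges $\{hW,hcW\}$ for $h\in E$. By Proposition~\ref{prop:normal}, the edges at the vertex $W$ correspond to $W/L$. The geodesics from $W$ to $hW$ correspond to the finitely many reduced paths representing $h$.

\subsection{Simplicity}

\begin{proposition}\label{prop:simple}
The group $S$ is simple.
\end{proposition}

\begin{proof}
We first show that every non-trivial normal subgroup $N$ of $E$ contains $S$. If $N\le W$, then $N$ fixes $X$ pointwise. But $\omega_\pi^{-1}L\omega_\pi\cap\omega_0^{-1}L\omega_0=1$ by Corollary~\ref{cor:bigon}. So there is some $h\in N\setminus W$.

Let $Y$ be the union of the geodesics from $y_0=W$ to $y_1=hW$. Choose a representative $h_y$ of each vertex $y$, with $h_{y_0}=1$ and $h_{y_1}=h$. Label the edge from $y$ to $y'$ by the arrow representing $h_y^{-1}h_{y'}$. We claim that $Y$ is a patch. Condition (P1) is clear. Condition (P2) follows from Proposition~\ref{prop:normal}(a) when both edges point towards $y_0$, or both towards $y_1$. Otherwise the two edges lie on a common geodesic, which we can flip.

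For large $k$, the finitely many flips involved are witnessed over $L_{k-1}$, and then $Y$ is a patch over $L_{k-1}$. So $Y$ is used at some stage. By \eqref{eq:strip} we have $z_{y_0}h=hz_{y_1}$, and hence $z_{y_0}=z_{y_1}$ in $E/N$. By the second equation of \eqref{eq:n}, this says that $d$ commutes with $c_0$ in $E/N$. Since $c_0$ commutes with all traversals, it now commutes with the elements $e^{-m_k}v^{-1}v'e^{m_k}$ of a star, and these generate $W$. So $c=c_0$ is central in $E/N$. The third type of square relator then kills $U$. This kills each $\Lambda_s$, since $\Lambda_s$ is conjugate into $U$. The steps generate $W$, so $W\le N$, and hence $S\le N$.

Now suppose that $N$ is a proper non-trivial normal subgroup of $S$, and put $N'=cNc$. Applying the above to $N\cap N'$ and $NN'$ gives $S=N\times N'$. In a direct product of two non-trivial groups, no element has infinite cyclic centralizer. We show that $fg$ does.

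No non-trivial power of $fg$ is conjugate in $W$ into $L$, because traces of elements of a given $L_k$ contain only boundedly long alternations of $f$-segments and $g$-segments. If $fg$ fixed a vertex of $X$ other than $W$, then some power would fix a geodesic, and so an edge at $W$. Hence $fg$ fixes only $W$, and its centralizer lies in $W$. This centralizer acts by translations on the axis of $fg$ in the Bass--Serre tree, and the action is faithful by (T1). So it is infinite cyclic.
\end{proof}

%-------------------------------------------------
\section{Computing the Dehn function}\label{sec:area}

We use the finite presentation of $E$ from Proposition~\ref{prop:fp}. An \emph{expression} is a product $w_0cw_1\cdots cw_n$ with specified \emph{coefficients} $w_j\in W$. Its \emph{size} is $n+\sum|w_j|$. We use two moves on expressions.

A \emph{cancellation} replaces $wclcw'$ by $w\theta(l)w'$. It does not increase size. A \emph{tight flip} writes a coefficient as $l\kappa_1l'$ as in Lemma~\ref{lem:tight}, and replaces
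\[
w\,c\,(l\kappa_1l')\,c\,w'\quad\text{by}\quad\bigl(w\theta(l)\kappa_4^{-1}\bigr)\,c\,\kappa_3^{-1}\,c\,\bigl(\kappa_2^{-1}\theta(l')w'\bigr).
\]
Since $\theta$ preserves length, this increases a size $x$ by $O(\mu(x))$.

\begin{lemma}\label{lem:size}
Starting from size at most $r$, any sequence of cancellations and at most $r$ tight flips produces an expression of size $O(r^3)$.
\end{lemma}

\begin{proof}
Say $m_k\le r<m_{k+1}$. Until the size reaches $m_{k+1}$, each flip adds $O(r)$, so the size is $O(r^2)$. If it does reach $m_{k+1}$, then $m_{k+1}=O(r^2)$, and until it reaches $m_{k+2}$ the size is $O(r^3)$. Since $m_{k+2}\ge2^r$, it never reaches $m_{k+2}$ when $r$ is large.
\end{proof}

Fix a scale $r$. \emph{Polynomial} will mean bounded by $Cr^a$, where $C$ may depend on $G$ but $a$ does not. By Proposition~\ref{prop:normal} and Lemma~\ref{lem:size}, every reduced path representing an element of polynomial word length has an expression of polynomial size.

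Let $\gamma(r)=\gamma_k$, where $k$ is maximal with $m_k\le2^r$. By \eqref{eq:sparse}, for every constant $C$ we have
\begin{equation}\label{eq:gamma}
\gamma(r)+\bd_G(C\gamma(r))=O(r^{1/4}).
\end{equation}
Call $w\in W$ \emph{small} if $|w|$ is polynomial and the $G$-syllables of $w$ have length $O(\gamma(r))$. A product of boundedly many small elements is small. The $G$-syllables of elements of $L_k$ have length at most $\gamma_k$, so elements of $L$ of polynomial length are small. By Lemma~\ref{lem:tight}, the same holds in $L\kappa L$.

\begin{lemma}\label{lem:first}
Consider reduced expressions of polynomial size for $h,h'\in E$, with first coefficients $w_0,w_0'$. If $h=h'$, or if the vertex $W$ lies on no geodesic from $hW$ to $h'W$, then $w_0^{-1}w_0'$ is small.
\end{lemma}

\begin{proof}
If $h=h'$, then $w_0L$ and $w_0'L$ are equal or adjacent, by Proposition~\ref{prop:normal}(a) applied to the inverse paths. So $w_0^{-1}w_0'$ is small. In the other case, Proposition~\ref{prop:normal}(b) shows that $h$ and $h'$ are represented by reduced paths with the same first arrow. Choose expressions of polynomial size for these paths, and apply the first case twice.
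\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
There is an integer $p\ge2$, independent of $G$, such that $\delta_E\preceq\bd_G+n^p$. Moreover, $G$ is undistorted in $E$.
\end{proposition}

\begin{proof}
Given a word of length $n$, we transform it into a reduced expression by treating its two halves recursively and then merging the results. Consider the merge for a subword of length $r$. In total $O(r^2)$ tight flips will be applied to this subword, so all sizes are polynomial.

\emph{Bookkeeping.} We store coefficients as normal words. Their $G$-syllables may be spelled by arbitrary words, and their other syllables are spelled geodesically. The \emph{excess} of a $G$-syllable spelled with $j$ letters is $\max(0,j-K\gamma(r))$. Here $K\ge1$ is a constant so large that the small elements arising below have no excess when spelled geodesically. Passing to a larger scale does not increase excess. We use two operations.
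\begin{itemize}
\item[(A)] Multiply two stored words. At most one pair of $G$-syllables merges, which creates excess at most $K\gamma(r)$. Cancelling a pair of $G$-syllables of total excess $x$ costs area at most
\[
\delta_G(x+2K\gamma(r))\le\delta_G(2x)+\delta_G(4K\gamma(r)).
\]
The last term, and all other costs, are polynomial.
\item[(B)] Suppose that a product of boundedly many stored words, of total excess $x$, represents a small element. Replace it by a geodesic spelling. This destroys the excess $x$. By (A), it costs $\bd_G(2x+O(\gamma(r)))$ plus a polynomial. By \eqref{eq:gamma}, this is at most $\bd_G(4x)$ plus a polynomial.
\end{itemize}

The relation $cl=\theta(l)c$ has polynomial area when $l\in L$ has polynomial length and both $l$ and $\theta(l)$ are spelled geodesically. To see this, write $l$ as a product of polynomially many generators of $L$, splitting each traversal into at most $\#P\le m_k\le|l|$ traversals that lie in groups $\Lambda_s$. All partial products are small, so (B) applies with $x=0$. For each of these traversals, the derivation in Proposition~\ref{prop:fp} has polynomial area, because $\delta_U$ is polynomially bounded.

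\emph{Merging.} Let $\sigma,\tau$ be the reduced paths obtained from the two halves. Write $\sigma\sim\sigma'\xi$ and $\tau\sim\xi^{-1}\tau'$ as in Proposition~\ref{prop:normal}(b). We may assume that the arrows of $\sigma'$ and $\tau'$ keep their original order. Perform these two permutations by shortest sequences of tight flips. Call the $j$th coefficient \emph{active} if $r_j$ is used.

While $r_j$ is not being used, the parts of the path on the two sides of the $j$th coefficient are transformed separately. By Lemma~\ref{lem:first} and its mirror image, this coefficient changes from $w$ to $ywy'$ with $y,y'$ small, however many flips occur. An active coefficient lies in some $L\kappa L$ whenever it is flipped, so it is small at all times. We spell it geodesically at the start, and keep it so, using (B). For an inactive coefficient we leave the spelling of $w$ alone, and keep separate geodesic spellings of $y$ and $y'$, again using (B).

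Next cancel $\xi\xi^{-1}$ from the middle outward. Each coefficient that is cancelled lies in $L$ and is stored as a product of boundedly many words, so (B) applies to it. We are left with an expression for $\sigma'\tau'$.

In $\sigma'$, the coefficients to the left of the original place of the first arrow destined for $\xi$ are untouched, except for the last one. Those to the right of that place are active. A symmetric statement holds for $\tau'$. So at most three surviving coefficients, including the one at the junction, are neither untouched nor already spelled geodesically. We multiply these out using (A). Thus the whole merge creates only $O(\gamma(r))$ excess.

\emph{Summing.} By \eqref{eq:gamma}, the total excess created in all merges is
\[
O\Bigl(\sum_{j\ge0}\frac n{2^j}\,2^{j/4}\Bigr)=O(n).
\]
This also bounds the total excess destroyed, and it shows that all spellings at scale $r$ have polynomial length. By superadditivity, the total area used is at most $\bd_G(Cn)+Cn^p$ for some $C$, where $p$ depends only on $U$.

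If the original word represents the identity, then the result is the empty word, by Proposition~\ref{prop:normal}(c). If it represents a non-trivial element of $G$, then the result is a single $G$-syllable, spelled with $O(n)$ letters.
\end{proof}

\subsection{The lower bound}

Write $W=(G\times\langle o_1\rangle)*_{\langle o_1\rangle}W'$, where $W'$ is generated by all the factors except $G$. In the tree of this splitting, the edges at the vertex $G\times\langle o_1\rangle$ are indexed by $G$. Let $\pr(w)\in G$ be the index of the edge pointing towards $wW'$. Then $\pr$ is the identity on $G$, and $\pr(w)^{-1}\pr(wy)$ is either trivial or a $G$-syllable of $y$.

Applying $\pr$ to first coefficients gives a map $E\to G$ whose Lipschitz constant on balls grows slowly with the radius. We remove this loss by working at all scales at once.

\begin{proposition}\label{prop:lower}
We have $\delta_G(n)=O(\delta_E(n)+n^{4/3})$.
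\end{proposition}

\begin{proof}
Take a relation of length $n$ in $G$, and a van Kampen diagram for it over $E$ of area at most $\delta_E(n)$. Thicken its edges to rectangles and its vertices to polygons, and triangulate all faces in a zigzag pattern. This gives a triangulated disk of bounded degree, with $N=O(\delta_E(n)+n)$ vertices and $O(n)$ boundary edges. Its vertices carry elements of $E$, with neighbors at bounded distance. We write $h$ for both a vertex and its element.

Apply Citation~\ref{cit:sep} to the vertex set, then to each remaining component, and so on. We obtain a nested family of connected vertex sets $K$. Each vertex $h$ lies in the separator of exactly one of them, say $K(h)$. We claim that there are maps $\psi_K\colon K\to G$ such that:
\begin{itemize}
\item[(i)] $\psi_K$ sends neighbors to points at distance $O(\gamma(\#K))$;
\item[(ii)] if $K\subseteq K'$, then $\psi_K$ and $\psi_{K'}$ are at distance $O(\gamma(\#K'))$ on $K$.
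\end{itemize}

Call $K$ \emph{central} if the vertex $W$ lies on a geodesic from $hW$ to $h'W$ for some $h,h'\in K$, possibly equal. The whole vertex set is central, as is any set containing a central one. Suppose that $K$ is central, and work at scale $\#K$. The geodesic has an expression of polynomial size, so some $q_K\in W$ lies at polynomial distance from all of $K$. For $h\in K$, choose a reduced expression of polynomial size for $q_K^{-1}h$, with first coefficient $w_0$. Put $\psi_K(h)=\pr(q_Kw_0)$.

If two elements differ by a generator on the right, then a reduced expression for one of them extends to a reduced expression for the other. So Lemma~\ref{lem:first} gives (i). If $K\subseteq K'$ are both central, then $q_{K'}^{-1}q_K\in W$ has length polynomial in $\#K'$. So the same lemma gives (ii).

If $K$ is a maximal non-central set and $K'$ is its parent in the family, then $\psi_{K'}(K)$ has diameter $O(\gamma(\#K'))$, by the second case of Lemma~\ref{lem:first}. Pick a point of this image, and use it as the constant value of the maps on $K$ and on all its descendants. This proves the claim.

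Now put $\psi(h)=\psi_{K(h)}(h)$, and extend $\psi$ over edges by geodesics in $G$. Each triangle is contained in $K(h)$ for one of its vertices $h$. By (i), (ii) and \eqref{eq:gamma}, its image has area $O((\#K(h))^{1/4})$. The degree is bounded and the separator of $K$ has $O((\#K)^{1/2})$ vertices, so the total area is $O(\sum_K(\#K)^{3/4})$. For each $j$, the sets with $(3/2)^j\le\#K<(3/2)^{j+1}$ are disjoint. Hence this sum is $O(N)$.

Finally, the map attached to the whole vertex set fixes the boundary vertices, as they lie in $G$. By (ii), $\psi$ moves them by $O(\gamma(N))$, and correcting this costs area $O(nN^{1/4})$. So the original relation has area $O(N+nN^{1/4})=O(N+n^{4/3})$ in $G$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{theorem}\label{thm:main}
There is an integer $p$ such that every finitely presented group $G$ with solvable word problem is an undistorted subgroup of a finitely presented simple group $S$ with
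\[
\delta_S(n)\simeq \bd_G(n)+n^p.
\]
\end{theorem}

\begin{proof}
Let $p$ be as in Proposition~\ref{prop:upper}, and let $Q$ be a finitely presented group with $\delta_Q\simeq n^p$, which exists by \cite{BMS}. The group $G'=G*Q$ has solvable word problem and retracts onto $G$. By Citation~\ref{cit:free} (or directly, if $G$ is trivial),
\[
\delta_{G'}\simeq\bd_{G'}\simeq\bd_G+n^p.
\]
Carry out the construction with $G'$ in place of $G$. The group $S$ has index two in $E$. So by Propositions~\ref{prop:fp}, \ref{prop:normal} and~\ref{prop:simple}, it is a finitely presented simple group containing $G'$. Proposition~\ref{prop:upper} shows that $G'$, and hence $G$, is undistorted, and that $\delta_S\preceq\bd_G+n^p$. Proposition~\ref{prop:lower} gives $\delta_{G'}\preceq\delta_S$, because $n^{4/3}=o(\delta_{G'}(n))$.
\end{proof}

\begin{corollary}\label{cor:main}
\textup{(a)} A superadditive function $f\succeq n^p$ is equivalent to the Dehn function of a finitely presented simple group if and only if it is equivalent to the Dehn function of a finitely presented group with solvable word problem.

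\textup{(b)} A finitely generated group has word problem in $\mathsf{NP}$ if and only if it embeds in a finitely presented simple group with polynomially bounded Dehn function. The embedding can be chosen undistorted.
\end{corollary}

\begin{proof}
For (a), one direction is Kuznetsov's theorem \cite{Kuz}. For the other, $\delta_G\simeq f$ implies $\bd_G+n^p\simeq f$, so Theorem~\ref{thm:main} applies. For (b), combine Theorem~\ref{thm:main} with Citation~\ref{cit:bors}.
\end{proof}

\begin{thebibliography}{BORS02}

\bibitem[BMS93]{BMS} G.~Baumslag, C.~F.~Miller III and H.~Short, \emph{Isoperimetric inequalities and the homology of groups}, Invent. Math. 113 (1993), 531--560.

\bibitem[Bir20]{Bir} J.-C.~Birget, \emph{The word problem of the Brin--Thompson group is coNP-complete}, J. Algebra 553 (2020), 268--318.

\bibitem[BORS02]{BORS} J.-C.~Birget, A.~Yu.~Olshanskii, E.~Rips and M.~V.~Sapir, \emph{Isoperimetric functions of groups and computational complexity of the word problem}, Ann. of Math. 156 (2002), 467--518.

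\bibitem[BB05]{BB} A.~Bj\"orner and F.~Brenti, \emph{Combinatorics of Coxeter groups}, Springer, 2005.

\bibitem[Bri93]{Bri} S.~G.~Brick, \emph{On Dehn functions and products of groups}, Trans. Amer. Math. Soc. 335 (1993), 369--384.

\bibitem[BM00]{BM} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000), 151--194.

\bibitem[Cam53]{Cam} R.~Camm, \emph{Simple free products}, J. London Math. Soc. 28 (1953), 66--76.

\bibitem[Gre90]{Gre} E.~R.~Green, \emph{Graph products of groups}, PhD thesis, University of Leeds, 1990.

\bibitem[Gro87]{Gro} M.~Gromov, \emph{Hyperbolic groups}, in Essays in group theory, Springer, 1987, 75--263.

\bibitem[GS99]{GS} V.~S.~Guba and M.~V.~Sapir, \emph{On Dehn functions of free products of groups}, Proc. Amer. Math. Soc. 127 (1999), 1885--1891.

\bibitem[Hig61]{Hig} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

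\bibitem[Kuz58]{Kuz} A.~V.~Kuznetsov, \emph{Algorithms as operations in algebraic systems}, Uspekhi Mat. Nauk 13 (1958), 240--241.

\bibitem[LT79]{LT} R.~J.~Lipton and R.~E.~Tarjan, \emph{A separator theorem for planar graphs}, SIAM J. Appl. Math. 36 (1979), 177--189.

\bibitem[LSW25]{LSW} C.~Llosa Isenrich, E.~Schesler and X.~Wu, \emph{Infinitely presented simple groups separated by homological finiteness properties}, arXiv:2510.01952.

\bibitem[Lor26]{Lor} A.~Lorrain, \emph{The Dehn function of Thompson's group $V$ is at most sextic}, arXiv:2608.03813.

\bibitem[Mig24]{Mig} M.~Migliorini, \emph{Thompson's group $T$ has quadratic Dehn function}, arXiv:2410.23088.

\bibitem[Ope26]{OAI} OpenAI, \emph{Finite algebraic envelopes and the Boone--Higman conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[SBR02]{SBR} M.~V.~Sapir, J.-C.~Birget and E.~Rips, \emph{Isoperimetric and isodiametric functions of groups}, Ann. of Math. 156 (2002), 345--466.

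\bibitem[Zar23]{Zar} M.~C.~B.~Zaremsky, \emph{Finitely presented simple groups with at least exponential Dehn function}, arXiv:2305.15176.

\end{thebibliography}

\end{document}
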